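\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rM}{r_{\mathcal{M}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Diameter and curvature beyond two-convexity]{Diameter and curvature control beyond two-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the diameter and curvature estimates of Gianniotis and Haslhofer from two-convex flows to all mean convex flows, with optimal exponents. Along a $k$-convex level set flow in $\R^{n+1}$, the intrinsic $(k-1)$-dimensional Hausdorff content and the $L^{n+1-k}$-norm of the curvature stay uniformly bounded. The diameter itself admits no uniform bound. This fails for four-convex flows before the first singular time, and for three-convex flows through singularities. For smooth ambient metrics arbitrarily close to the flat one, we construct three-convex spheres that shrink to a point while their intrinsic diameter tends to infinity.
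\end{abstract}

\maketitle

\section{Introduction}

Consider a closed embedded hypersurface $M_0\subset\R^{n+1}$ and its evolution $\mathcal M=\{M_t\}$ by mean curvature. The area and the extrinsic diameter decrease, whereas the second fundamental form $A$ blows up in finite time. It is much less clear what happens to the intrinsic diameter and to the integrals of $|A|^p$. The two are linked by Topping's inequality \cite{To}
\[
\diam(M_t,d_t)\le C_n\int_{M_t}|H|^{n-1}\,d\mu_t .
\]

Recall that $M_0$ is \emph{$k$-convex} if the sum $\lambda_1+\dots+\lambda_k$ of its $k$ smallest principal curvatures is positive. The case $k=n$ is mean convexity. For such data the level set flow continues the evolution through singularities, and Cheeger--Haslhofer--Naber \cite{CHN} proved
\begin{equation}\label{eq:CHN}
\sup_t\int_{M_t}|A|^p\,d\mu_t<\infty\qquad\text{for }p<n+1-k;
\end{equation}
see also Head \cite{He} for $k=2$. In the two-convex case, Gianniotis--Haslhofer \cite{GH} reached the endpoint $p=n-1$, and bounded the intrinsic diameter in terms of the geometric parameters of $M_0$. Du \cite{Du} extended these bounds to flows with neck or conical singularities, and Huang--Jiang \cite{HJ} to all closed embedded surfaces in $\R^3$. In all of these extensions the cylindrical singularities have at most one flat direction. For general $k$, Fang--Li \cite{FL} obtained sharp volume bounds for neighborhoods of the singular strata. These control each curvature scale separately, which corresponds to a weak-type estimate at the endpoint. Two questions remain.

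\begin{question}[Curvature control]
Does \eqref{eq:CHN} hold with $p=n+1-k$ for every $k$?
\end{question}

\begin{question}[Diameter control]
Does the diameter bound of \cite{GH} hold for all mean convex flows? If not, what replaces it?
\end{question}

We answer both. Let $d_t$ be the intrinsic distance on the regular part of $M_t$, with different components at infinite distance. Define the intrinsic Hausdorff content by
\[
\HH^p_\infty(M_t,d_t)=\inf\sum_a\diam(E_a,d_t)^p,
\]
where $\{E_a\}$ runs over the countable covers of the regular part. For $p=1$ this is the sum of the diameters of the components. Thus the case $k=2$ of our first theorem contains the diameter bound of \cite{GH}. The parameters $\alpha,\beta,\gamma,\mathcal A$ are those used there; see Section \ref{sec:mcf}.

\begin{theorem}[Intrinsic size control]\label{thm:content}
Let $2\le k\le n$. The level set flow of a closed embedded $k$-convex hypersurface in $\R^{n+1}$ satisfies
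\[
\HH^{k-1}_\infty(M_t,d_t)\le C(n,\alpha,\beta,\gamma,\mathcal A)\qquad\text{for all }t\ge0 .
\]
For all $k$ and $n$, this is false if $k-1$ is replaced by any $p\in(0,k-1)$.
\end{theorem}

The bound follows from an endpoint estimate for the regularity scale $\rM(x,t)$. This is the supremum of all $r\le1$ such that $M_{t'}\cap B_r(x)$ is a smooth graph with $|A|\le 1/r$ whenever $t'\ge0$ and $|t'-t|<r^2$.

\begin{theorem}[Sharp regularity estimate]\label{thm:reg}
Under the same assumptions, for all $t\ge0$ and all balls $B_R$ with $R\le1$,
\[
\int_{M_t\cap B_R}\rM^{-(n+1-k)}\,d\mu_t\le CR^{k-1},\qquad
\int_{M_t}|A|^{n+1-k}\,d\mu_t\le C,
\]
where $C=C(n,\alpha,\beta,\gamma,\mathcal A)$. The exponent $n+1-k$ cannot be increased.
\end{theorem}

In particular, $\int_{M_t}|A|$ stays bounded along every mean convex flow, in every dimension. The diameter bound itself does not survive.

\begin{theorem}[Failure of diameter control]\label{thm:fail}\leavevmode
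\begin{enumerate}
\item[(a)] For $n\ge4$ there are embedded four-convex spheres $M^i_0\subset\R^{n+1}$, converging smoothly to an embedded four-convex sphere, and times $t_i$ before the first singular time of $M^i_t$, such that $\diam(M^i_{t_i},d_{t_i})\to\infty$.
\item[(b)] For $n\ge3$ there are closed embedded three-convex hypersurfaces $M^i_0\subset\R^{n+1}$, converging smoothly to such a hypersurface, and times $t_i$, such that $M^i_{t_i}$ is smooth and has a component whose intrinsic diameter tends to infinity.
\end{enumerate}
\end{theorem}

So the components of $k$-convex level set flows obey a uniform diameter bound exactly when $k\le2$. If the ambient metric is only assumed smooth, the diameter can blow up along a single flow.

\begin{theorem}[Infinite diameter at the first singular time]\label{thm:riem}
For $n\ge3$ there are smooth metrics on $\R^{n+1}$, Euclidean outside the unit ball and arbitrarily close to the Euclidean metric in $C^\infty$, that admit a smooth mean curvature flow $\{M_t\}_{t\in[t_*,0)}$ of embedded three-convex spheres shrinking to a point, with
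\[
\diam(M_t,d_t)\ge c\,\exp\sqrt{\log(1/|t|)}\longrightarrow\infty\qquad\text{as }t\nearrow0 .
\]
\end{theorem}

We leave two Euclidean questions open. One is whether the diameter can be unbounded along a single flow. The other is whether part (a) of Theorem \ref{thm:fail} has a three-convex version. The proof of Theorem \ref{thm:riem} uses a function vanishing to infinite order, and the analyticity results of Fang--Han--Wang \cite{FHW} for necks suggest that this mechanism is absent in flat space.

Here are the ideas of the proofs. For Theorem \ref{thm:reg} we stop at the scale where the Gaussian density leaves that of $\R^{k-1}\times S^{n+1-k}$. Above this scale the axis does not tilt, by the {\L}ojasiewicz inequality of Colding--Minicozzi \cite{CM1}, and this gives a packing bound, as in \cite{CM2,GH,FL,HJ}. Below it, the covering argument of \cite{CHN} gains a dimension, so the remaining scales can be summed.

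For the examples, think of a thin domain $\{|z|^2\le 2m(v(y)-t)\}$ with $z\in\R^{m+1}$. Its boundary lies over the set $\{v\ge t\}$. If $y$ has at least two components, this set can be a long spiral, however small $v$ is. Our main tool is a localized maximum principle for the linearized arrival time equation (Lemma \ref{lem:mp}). It holds through singularities, and lets us read off $v$ from the smooth part of the flow. To obtain a spiral before any singularity has formed, we perturb a two-sphere of degenerate neckpinches, so that $v$ is modeled on
\[
-\xi^3+3\omega_3\xi+b(\omega),\qquad(\xi,\omega)\in\R\times S^2 .
\]
For suitable $b$ this function has no critical points, and yet one of its superlevel sets has a long spiral overhang.

Several ingredients have precedents. Degenerate neckpinches go back to \cite{AAG,AV}, and the iteration in Proposition \ref{prop:base} is an improvement of flatness in the style of Savin \cite{Sa}. Jacobi fields are used to perturb cylindrical singularities in \cite{SX,Sz}. Tsiamis \cite{Ts} used smooth perturbations of the ambient metric to prescribe singular sets.

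Section \ref{sec:prelim} collects known results. Section \ref{sec:est} proves the estimates in Theorems \ref{thm:content} and \ref{thm:reg}, and Section \ref{sec:lin} treats the linearized equation. Section \ref{sec:tube} proves the optimality of the exponents and Theorem \ref{thm:fail}(b). Sections \ref{sec:pre} and \ref{sec:riem} prove Theorem \ref{thm:fail}(a) and Theorem \ref{thm:riem}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Mean convex flows}\label{sec:mcf}
Let $M_0=\partial K$ be $k$-convex, with $K$ a smooth compact domain. We choose positive constants such that $M_0$ has area at most $\mathcal A$, satisfies $H\le\gamma$ and $\lambda_1+\dots+\lambda_k\ge\beta H$, and is $\alpha$-noncollapsed. The last condition means that each point has interior and exterior tangent balls of radius $\alpha/H$.

The level set flow is $K_t=\{u\ge t\}$, $M_t=\{u=t\}$, where the \emph{arrival time} $u$ vanishes on $\partial K$ and is the viscosity solution \cite{CGG,ES} of
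\[
\F[u]:=-\Delta u+\nabla^2u(\nu,\nu)=1,\qquad \nu=\nabla u/|\nabla u| .
\]
A regular level set of any function $U$ has second fundamental form $-\nabla^2U/|\nabla U|$ and mean curvature $\F[U]/|\nabla U|$. Hence $H=1/|\nabla u|$, and if $K$ is a superlevel set of $U$, then
\begin{equation}\label{eq:bdry}
\nabla u=\nabla U/\F[U]\quad\text{on }\partial K .
\end{equation}
By the avoidance principle, a smooth perturbation of $K$ of size $\eps$ changes $u$ by $O(\eps)$. We also use the following results.

\begin{enumerate}
\item[(F1)] The level set flow is a Brakke flow of multiplicity one. It remains $\alpha$-noncollapsed, and $\lambda_1+\dots+\lambda_k\ge\beta H$ at regular points \cite{W1,An,HK,CHN}.
\item[(F2)] If an $\alpha$-noncollapsed flow is defined in $B_r(x)\times(t-r^2,t]$, with $x\in M_t$ and $H(x,t)\le1/r$, then $|\nabla^lA|(x,t)\le C_l(\alpha)r^{-l-1}$ \cite[Thm.~1.8]{HK}.
\item[(F3)] The function $u$ is $C^{1,1}$ and everywhere twice differentiable. Its critical points are the singular points, and it is smooth elsewhere. At a critical point with tangent flow $\R^l\times S^{n-l}$, the Hessian is $-\frac1{n-l}$ times the orthogonal projection with kernel $\R^l$ \cite{CM3}. By (F1), $l\le k-1$.
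\item[(F4)] The critical set has finite $\HH^{k-1}$-measure \cite{CM2,FL}.
\end{enumerate}
By (F3), $u(x')-u(x)=o(|x'-x|^2)$ as $x'\to x$ within the critical set. With (F4) this shows that almost every time slice is smooth if $k=3$, as in \cite{CM2}.

If $|\nabla^2u|\le\Lambda$, then $|\nabla u|$ is comparable to $|\nabla u(x)|$ on the ball of radius $|\nabla u(x)|/2\Lambda$ about $x$. When this ball lies in $K$, the interior estimates of \cite{EH} give
\begin{equation}\label{eq:interior}
|\nabla^lu(x)|\le C_l(\Lambda)|\nabla u(x)|^{2-l}.
\end{equation}
Lemma \ref{lem:hess} provides a uniform $\Lambda$ for the families of domains used below.

\subsection{Gaussian densities}
For fixed $t$ and $0<r\le\sqrt t$, put
\[
\Theta(x,r)=(4\pi r^2)^{-n/2}\int_{M_{t-r^2}}e^{-|x'-x|^2/4r^2}\,d\mu(x').
\]
By Huisken's monotonicity formula, $\Theta$ is bounded and nondecreasing in $r$, and $\mu_t(B_r)\le Cr^n$. Consequently $|\nabla_x\Theta|\le C/r$. The local regularity theorem \cite{W2} gives $\delta_*>0$ such that, for $x\in M_t$ and $r\le1$,
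\begin{equation}\label{eq:white}
\Theta(x,r)\le1+\delta_*\quad\Longrightarrow\quad \rM(x,t)\ge cr .
\end{equation}
Let $\Theta_l$ be the density of $\R^l\times S^{n-l}$, where $l=n$ stands for a hyperplane. Then $1=\Theta_n<\Theta_0<\dots<\Theta_{n-1}$. We need the following quantitative form of the uniqueness theorem of \cite{CM1}; compare \cite[Prop.~4.1]{GH}.

\begin{theorem}[{Fang--Li \cite[Thm.~3.2]{FL}}]\label{thm:uniq}
For each $\eps>0$ there is $\delta>0$, depending also on $n$, $\alpha$ and a bound for $\Theta$, such that the following holds. Suppose that $x\in M_t$, $r_1\le\delta^2r_2$, and $\Theta(x,r_2)-\Theta(x,r_1)\le\delta$. Then there is a single shrinker $Z=V\times S^{n-l}$, with $V$ an $l$-dimensional subspace, such that $r^{-1}(M_{t-r^2}-x)$ is $\eps$-close to $Z$ in $C^{\lfloor1/\eps\rfloor}(B_{1/\eps})$ for all $r\in[r_1/\delta,\delta r_2]$.
\end{theorem}

We decrease $\delta$ so that three further conclusions hold. By (F1), either $l\le k-1$ or $l=n$. For $r$ in the stated range, $|\Theta(x,r)-\Theta_l|<\eps$. Finally, since $K_t$ is contained in all earlier slices,
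\begin{equation}\label{eq:near}
\dist(x'-x,V)\le\eps r\quad\text{for all }x'\in M_t\cap\bar B_r(x),\qquad\text{if }l<n .
\end{equation}

\subsection{Spirals}\label{sec:spiral}
Let $(\varrho,\vartheta)$ be polar coordinates in the plane. Suppose that a path crosses the annulus $\varrho_1\le\varrho\le\varrho_2$ without meeting the spiral $\vartheta=\psi(\varrho)$. Then $\vartheta-\psi(\varrho)$ changes by less than $2\pi$ during the crossing, so the length of the path is at least
\begin{equation}\label{eq:spiral}
\varrho_1\bigl(|\psi(\varrho_2)-\psi(\varrho_1)|-2\pi\bigr).
\end{equation}

On $S^2$ we use stereographic coordinates $(p_1,p_2)$ in which the hemisphere $\{\omega_3\ge0\}$ is the unit disc, and polar coordinates centered at $(\frac12,0)$. Given $N$, fix a smooth function $\psi_N$ equal to $N$ on $[0,\frac1{10}]$ and to $0$ on $[\frac15,\infty)$. Let $\Gamma_+$ and $\Gamma_-$ be the arcs $\vartheta=\psi_N(\varrho)$ and $\vartheta=\psi_N(\varrho)+\pi$ in the annulus $\frac1{10}\le\varrho\le\frac15$. A path that crosses this annulus and avoids $\Gamma_-$ has length at least $c(N-2\pi)$, with $c>0$ universal.

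\section{Estimates at the critical exponent}\label{sec:est}

Put $j=k-1$. Constants in this section depend only on $n,\alpha,\beta,\gamma,\mathcal A$. There is $t_0>0$ such that $\rM\ge c$ for $t\le t_0$, so we fix $t\ge t_0$.

\subsection{Packing at the stopping scale}
Let $\eps_0\le\frac1{10}$ be less than a third of the smallest gap between the numbers $\Theta_l$. Let $\delta_0$ be the corresponding constant in Theorem \ref{thm:uniq}, and put $\delta=\frac13\min\{\delta_0,\eps_0,\delta_*\}$. Since $\Theta$ is bounded and monotone, Theorem \ref{thm:uniq} applies with $\eps=\delta$ at some scale that is bounded below. Hence there is $r_0>0$ with
\begin{equation}\label{eq:top}
\Theta(x,r_0)\le\Theta_j+\delta\qquad\text{for all }x\in M_t .
\end{equation}
It suffices to treat balls $B_R$ with $R\le\delta_0r_0/2$. For $x\in M_t$ let $\sigma(x)$ be the minimum of $R$ and
\[
\inf\{r+|x-x'|:\ x'\in M_t,\ 0<r\le r_0,\ \Theta(x',r)\ge\Theta_j-\delta\}.
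\]
This function is $1$-Lipschitz, and
\begin{equation}\label{eq:below}
\Theta(x,r)<\Theta_j-\delta\qquad\text{for }r<\sigma(x).
\end{equation}
If $\sigma(x)<R$, monotonicity and the gradient bound give $\Theta(x,r)\ge\Theta_j-2\delta$ for $C\sigma(x)<r\le r_0$. In particular $\sigma>0$ at regular points. By \eqref{eq:top} and \eqref{eq:near}, there is $C_1>2$ such that each regular point $x$ has a $j$-plane $V_x$ with
\begin{equation}\label{eq:cone}
\dist(x'-x,V_x)\le\tfrac1{10}|x'-x|
\end{equation}
whenever $x'\in M_t$ and $C_1\sigma(x)\le|x'-x|\le2R$. (If $\sigma(x)=R$, this is vacuous.)

By Vitali's lemma, there are regular points $x_a\in M_t\cap B_R$, with $\sigma_a=\sigma(x_a)$, such that the balls $B_{\sigma_a/10}(x_a)$ are disjoint and the balls $B_{\sigma_a/2}(x_a)$ cover the regular part of $M_t\cap B_R$.

\begin{proposition}\label{prop:pack}
We have $\sum_a\sigma_a^j\le CR^j$.
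\end{proposition}

\begin{proof}
After splitting the indices into a bounded number of classes, we may assume that the orthogonal projections onto the planes $V_{x_a}$ are within $\frac1{10}$ of one projection $\pi$. For $a\ne b$ we have $|x_a-x_b|\ge(\sigma_a+\sigma_b)/10$. If $|x_a-x_b|\ge C_1\min\{\sigma_a,\sigma_b\}$, then \eqref{eq:cone} gives $|\pi x_a-\pi x_b|\ge|x_a-x_b|/2$. In that case the $j$-discs of radii $\sigma_a/20$ and $\sigma_b/20$ about $\pi x_a$ and $\pi x_b$ are disjoint.

For fixed $a$, the remaining indices $b$ satisfy $|x_a-x_b|<C_1\sigma_a$ and $\sigma_b>\sigma_a/10C_1$, so there are at most $C$ of them. Thus the discs have bounded overlap, and they lie in a disc of radius $2R$.
\end{proof}

\subsection{Summing the smaller scales}

\begin{proposition}\label{prop:small}
We have $\int_{M_t\cap B_{\sigma_a/2}(x_a)}\rM^{j-n}\,d\mu_t\le C\sigma_a^j$.
\end{proposition}

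\begin{proof}
We follow the covering argument of \cite{CHN}. Let $\rho_i=\kappa^i\sigma_a/4$, where $\kappa=\kappa(n)$ is chosen below, and put
\[
E_p=\{x\in M_t\cap B_{\sigma_a/2}(x_a):\ \Theta(x,\rho_p)>1+\delta\}.
\]
Let $\delta_1$ be the constant of Theorem \ref{thm:uniq} for $\eps=\min\{\kappa,\delta\}$. Call $i$ \emph{good} for $x$ if $\rho_i\le\delta_1\rho_0$ and $\Theta(x,\rho_i/\delta_1)-\Theta(x,\delta_1\rho_i)\le\delta_1$. By monotonicity, at most $Q$ indices fail to be good, where $Q$ is independent of $x$.

Let $x\in E_p$, and let $i<p$ be good for $x$. By \eqref{eq:below} we have $1+\delta<\Theta(x,\rho_i)<\Theta_j-\delta$, so the axis in Theorem \ref{thm:uniq} has dimension at most $j-1$. By \eqref{eq:near}, $M_t\cap\bar B_{\rho_i}(x)$ is covered by $C_2\kappa^{1-j}$ balls of radius $\rho_{i+1}/2$, with $C_2=C_2(n)$. For any other index, $C_2\kappa^{-n-1}$ such balls suffice.

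Split $E_p$ into at most $(p+1)^Q$ classes, according to which indices below $p$ are good. Cover each class inductively by balls centered in it. This covers $E_p$ by $C(p+1)^Q(C_2\kappa^{1-j})^p$ balls of radius $\rho_p$. With $\kappa=1/2C_2$ we obtain
\[
\rho_p^{j-n}\mu_t(E_p)\le C(p+1)^Q2^{-p}\sigma_a^j .
\]
By \eqref{eq:white}, $\rM\ge c\rho_p$ off $E_p$. The integral is therefore at most $C\sigma_a^j+C\sum_p\rho_{p+1}^{j-n}\mu_t(E_p)\le C\sigma_a^j$.
\end{proof}

The two propositions give the local estimate of Theorem \ref{thm:reg}, since the singular set has $\mu_t$-measure zero. The area and curvature of $M_0$ bound the number and the diameters of its components. So $K$ is covered by $C$ unit balls, and the global estimate follows.

For Theorem \ref{thm:content}, choose disjoint balls $B_{cr_a}(x_a)$, with $r_a=\rM(x_a,t)$ and $c$ small, whose fivefold dilates cover the regular part of $M_t$. Each dilate meets $M_t$ in a set of intrinsic diameter at most $r_a$. Each ball contributes at least $c'r_a^j$ to $\int\rM^{j-n}$. Hence $\sum_ar_a^j\le C$.

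\section{The linearized equation}\label{sec:lin}

\subsection{A localized maximum principle}
Let $u$ be an arrival time with $|\nabla^2u|\le\Lambda$. Constants now depend only on $n$ and $\Lambda$. At regular points, the linearization of $-\F$ at $u$ is
\[
Lh=\Delta h-\nabla^2h(\nu,\nu)-\frac{2}{|\nabla u|}\nabla^2u(\nu,\nabla^\top h),
\]
where $\nabla^\top$ is the gradient along the level sets. Along the flow this is the parabolic operator $\Delta_{M_t}-\partial_t+2\nabla^\top\log H\cdot\nabla^\top$. The evolution equation of $H$ gives $L(\phi/H)=H^{-1}(\Delta_{M_t}-\partial_t+|A|^2)\phi$. In particular,
\begin{equation}\label{eq:Lids}
Lu=-1,\qquad L(\phi|\nabla u|)=\phi|A|^2|\nabla u|\quad\text{for affine functions }\phi .
\end{equation}
The symmetries of the equation provide solutions of $Lh=0$: the constants, $Xu$ for any Killing field $X$, and $u-\frac12(x-x_0)\cdot\nabla u$. By (F3) these are differentiable everywhere.

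Critical points are handled by the following observation.
\begin{enumerate}
\item[($*$)] Let $x_1$ be a critical point of $u$. If $f_1$ is differentiable at $x_1$, and $f_2$ is continuous with $f_2(x_1)>0$, then $f=f_1+f_2|\nabla u|$ has no local maximum at $x_1$.
\end{enumerate}
Indeed, by (F3) there is a vector $e$ with $\nabla^2u(x_1)e\ne0$, and then $f(x_1+\tau e)+f(x_1-\tau e)-2f(x_1)\ge c|\tau|$ for small $\tau$.

\begin{lemma}\label{lem:mp}
Let $D\subset K$ be open, $x_0\in D$, and $u(x_0)<T\le\infty$. Let $h$ be continuous on $\bar D\cap\{u<T\}$. In $D\cap\{u<T\}$, assume that $h$ is differentiable at the critical points of $u$ and smooth elsewhere, with $Lh\ge0$ at regular points where $h>0$. If $\rho^2\ge u(x_0)-\inf_Du$, then
\[
h(x_0)\le C\sup\bigl\{e^{-|x-x_0|/\rho}h_+(x):\ x\in\partial D,\ u(x)<T\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $\psi(\xi)=\rho\xi/(\rho+\xi)$ for $\xi\ge0$. Then $0\le\psi\le\rho$, $0<\psi'\le1$, $\psi'\ge1-2\xi/\rho$ and $|\psi''|\le2/\rho$. From \eqref{eq:Lids} and $|A|^2\ge H^2/n$ we get
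\begin{equation}\label{eq:psi}
L\psi(|\nabla u|)\ge\frac1{n|\nabla u|}-\frac C\rho .
\end{equation}
This term absorbs the unbounded drift of $L$. Namely,
\[
\Phi=\sqrt{\rho^2+|x-x_0|^2}-2n\Lambda\psi(|\nabla u|)
\]
satisfies $L\Phi\le C/\rho$ and $|\nabla\Phi|\le C$. For large $C'$, the function
\[
W=\exp\bigl(\Phi/\rho+C'(u-\inf\nolimits_Du)/\rho^2\bigr)
\]
therefore satisfies $LW<0$, $W\ge ce^{|x-x_0|/\rho}$ and $W(x_0)\le C$.

Suppose that $S>0$ and $h\le SW$ on $\partial D\cap\{u<T\}$. Take $u(x_0)<T'<T$ and $\eps>0$. If $f=h-SW-\eps/(T'-u)$ were positive somewhere in $D\cap\{u<T'\}$, it would have a positive interior maximum. This cannot occur at a regular point, where $Lf>0$, nor at a critical point, by ($*$). Letting $\eps\to0$ gives $h(x_0)\le CS$.
\end{proof}

The proof uses $u$ only on $\bar D\cap\{u<T\}$. Note also that the lemma contains the usual weak maximum principle.

\begin{lemma}\label{lem:inhom}
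If $\{t_1\le u\le t_2\}$ contains no critical points and $|Lf|\le B/|\nabla u|$ there, then $|f|\le\sup_{M_{t_1}}|f|+CB\sqrt{t_2-t_1}$ on this set.
\end{lemma}

\begin{proof}
Let $\rho^2=t_2-t_1$. By \eqref{eq:psi}, $Z=n\rho-n\psi(|\nabla u|)+C(u-t_1)/\rho$ satisfies $LZ\le-1/|\nabla u|$ and $0\le Z\le C\rho$. Apply the maximum principle to $\pm f-BZ$.
\end{proof}

\subsection{Symmetric flows}
Write $x=(y,z)$, $s=|y|$ and $\omega=y/s$. Suppose that $u$ and $\chi$ are invariant under rotations of $y$, and let $Y(\omega)$ be a spherical harmonic with eigenvalue $\mu\ge0$. Since $\nabla Y$ is tangent to the orbits,
\begin{equation}\label{eq:sep}
L(Y\chi)=Y\,(L\chi-\mu s^{-2}\chi).
\end{equation}
In the next two lemmas we assume instead that $z\in\R^{m+1}$, $m\ge1$, and that all domains and functions in the hypotheses are $O(m+1)$-invariant. We call $\{z=0\}$ the axis, and put $\theta=-|z|^2/2m$.

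\begin{lemma}\label{lem:mono}
If $z\cdot\nabla_zu+c|z|^2|\nabla u|\le0$ on $\partial K$ for some $c>0$, then strict inequality holds at all interior points off the axis. In particular, $u$ decreases in $|z|$, and its critical points lie on the axis.
\end{lemma}

\begin{proof}
The function $f=\partial_{z_1}u+cz_1|\nabla u|$ is nonpositive on the boundary of $K\cap\{z_1>0\}$. By \eqref{eq:Lids} and ($*$) it has no local maximum inside, so it is negative there.
\end{proof}

The hypothesis holds whenever $K=\{|z|^2\le q(y)\}$ and $0$ is a regular value of $q$.

\begin{lemma}\label{lem:cal}
Let $u_i$ be arrival times on $B_1$, normalized by $u_i(0)=0$, with $|\nabla^2u_i|\le\Lambda$ and $\nabla_yu_i\to0$ uniformly.
\begin{enumerate}
\item[(a)] We have $u_i\to\theta$ in $C^1$, and locally smoothly off the axis.
\item[(b)] Let $h_i$ be differentiable solutions of $L_ih_i=0$ on $B_1\cap\{u_i<T_i\}$, with $|h_i|\le1$ and $\liminf T_i\ge0$. Along a subsequence,
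\[
\sup_{B_{1/2}\cap\{u_i<T_i\}}|h_i-V(y,\theta)|\to0,
\]
and $h_i\to V$ locally smoothly in $B_1\setminus\{z=0\}$. Here $\partial_\theta V=\Delta_yV$ and $|V|\le1$, so $V$ is smooth up to $\theta=0$, with universal interior bounds.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $C^1$ limit of the $u_i$ is a viscosity solution depending only on $|z|$. Its radial derivative equals $-|z|/m$ wherever it is nonzero, and constants are not solutions. With \eqref{eq:interior} this proves (a).

On invariant functions the limiting operator is $\Delta_y-\partial_\theta$. Parabolic estimates give subsequential convergence off the axis. If $x_i\to x=(y,0)$ with $|y|\le\frac12$, apply Lemma \ref{lem:mp} to $\pm(h_i-V(y,0))$ on $B_{1/4}(x)\cap\{|z|<\rho\}$. This gives $\limsup|h_i(x_i)-V(y,0)|\le C(\rho+e^{-1/4\rho})$ for every small $\rho$.
\end{proof}

We will mostly apply this lemma to rescalings $r^{-2}(u(x+r\,\cdot)-u(x))$ about points $x$ of the axis.

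\section{Perturbing a collapsing tube}\label{sec:tube}

Let $2\le k\le n$ and $(y,z)\in\R^k\times\R^{n+1-k}$. Consider the $k$-convex domain
\[
K=\{(s-1)^2+|z|^2\le(2k)^{-2}\}.
\]
At a critical point of $u$, the $k-1$ orbit directions lie in the kernel of the Hessian. By (F3), the point is a nondegenerate maximum on the cross-section $\{\omega=\text{const}\}$. Before the first singular time $T$ the cross-sections of $K_t$ are connected. Hence $T=\max u$, and the flow collapses smoothly onto a single orbit $\Sigma$. Moreover, $\int_{M_t}|A|^p$ is comparable to $(T-t)^{(n+1-k-p)/2}$. This completes the proof of Theorem \ref{thm:reg}.

\begin{proposition}\label{prop:pattern}
Let $E_+,E_-\subset S^{k-1}$ be disjoint compact sets. There are domains $\tilde K$, arbitrarily close to $K$ in $C^\infty$, such that for all $t$ in some open interval, $\tilde K_t$ contains a set $\{(s_*\omega,z_*):\omega\in E_+\}$ and contains no point with $\omega\in E_-$.
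\end{proposition}

\begin{proof}
For $\mu\ge0$, let $\chi$ solve $L\chi=\mu s^{-2}\chi$ on $\{u<T\}$ with $\chi=1$ on $\partial K$. Then $e^{-4\mu u}\le\chi\le1$, and $\max_{M_t}\chi$ decreases to some $c_\mu>0$. Every blowup limit of $\chi$ at $\Sigma$ solves the heat equation on a shrinking sphere $S^{n+1-k}$, with spatial maximum $c_\mu$ at all times. By the strong maximum principle it is constant. Thus $\chi\to c_\mu$ at $\Sigma$.

Choose a polynomial $b$ with $\pm b>2$ on $E_\pm$, and expand it in spherical harmonics. By \eqref{eq:sep} there is a solution of $Lh=0$ on $\{u<T\}$ such that $Xh\to Xb$ at $\Sigma$ for all rotation fields $X$ of $\R^k$. Move $\partial K$ outward by $\eps Hh$, and let $u_\eps$ be the new arrival time. By smooth dependence on the initial data, $\eps^{-1}Xu_\eps\to Xh$ locally uniformly in $\{0<u<T\}$.

Let $D=\{u>T-\rho^2\}$ and $x_1\in D$. Apply Lemma \ref{lem:mp} for $u_\eps$, at scale $2\rho$, to $\pm(\eps^{-1}Xu_\eps-Xb(\omega(x_1)))$. It follows that $\sup_D|\eps^{-1}Xu_\eps-Xb|$ is as small as we wish, if first $\rho$ and then $\eps$ are chosen small. Integrating along the orbits, we find a continuous function $\bar u(s,z)$ with
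\[
|u_\eps-\bar u(s,z)-\eps b(\omega)|\le\eps\quad\text{on }\bar D .
\]
Let $\bar u$ attain its maximum $\bar t=T+O(\eps)$ at $(s_*,z_*)$. Outside $D$ we have $u_\eps\le T-\rho^2+O(\eps)$. The conclusion therefore holds for $|t-\bar t|<\eps$.
\end{proof}

\begin{proof}[Optimality in Theorem \ref{thm:content}]
Let $E_+$ be a union of at least $cw^{1-k}$ discs of radius $w$ whose doubles are disjoint, and let $E_-$ be the union of the boundaries of the doubles. By (F4) we can choose $t$ such that the singular set of $\tilde M_t$ is $\HH^{k-1}$-null. The Lipschitz map $\omega$ then sends the regular part onto almost all of each disc, and points over different discs lie in different components. Hence $\HH^p_\infty(\tilde M_t,d_t)\ge cw^{1-k+p}$ for $0<p<k-1$. This is unbounded as $w\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}(b)]
Take $k=3$ and $E_\pm=\Gamma_\pm$, and choose $t$ such that $\tilde M_t$ is smooth. Let $K'$ be the component of $\tilde K_t$ containing the lift of $\Gamma_+$. The boundary $M'$ of the unbounded component of $\R^{n+1}\setminus K'$ is a component of $\tilde M_t$. It meets each ray $s\mapsto(s\omega,z_*)$ with $\omega\in\Gamma_+$. So $\omega(M')$ contains $\Gamma_+$ and misses $\Gamma_-$. By Section \ref{sec:spiral}, $\diam M'\ge c(N-2\pi)$, and $N$ is arbitrary.
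\end{proof}

\section{Long geodesics before the first singular time}\label{sec:pre}

Throughout this section $n\ge4$, $m=n-3$, and $(y,z)\in\R^3\times\R^{m+1}$.

\subsection{A sphere of degenerate neckpinches}
For $|a|\le\frac1{10}$, let $V_a(y,\theta)$ be the polynomial solution of the heat equation with $V_a(y,0)=-(s^2-1)^3+as^2$. For small $\delta>0$ put
\[
U=1+\delta V_a(y,-1)-|z|^2/2m,\qquad K=\{U\ge0\}.
\]
This is a smooth ball on which $s\le C\delta^{-1/6}$. So the derivatives of $\delta V_a$ of positive order tend to zero with $\delta$, uniformly near $K$. The projection onto the $z$-factor has trace at least $1$ on each $4$-plane, and trace between $m$ and $m+1$ on each hyperplane. Hence $\partial K$ is four-convex and $\frac34\le\F[U]\le3$ there. By Lemma \ref{lem:hess}, $|\nabla^2u|\le\Lambda$ independently of $a$ and $\delta$. Comparison with a cylinder gives $u\le2$.

By \eqref{eq:bdry} and Lemma \ref{lem:mp}, $|\nabla_yu|\le C\delta(1+s)^5$. As in Lemma \ref{lem:cal}, it follows that $u\to1+\theta$ as $\delta\to0$, and that $\delta^{-1}\nabla_yu$ subconverges to a solution of the heat equation. The limit grows polynomially, and its initial values are given by \eqref{eq:bdry}. By uniqueness,
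\begin{equation}\label{eq:limit}
\delta^{-1}\nabla_yu\to\nabla_yV_a(y,\theta)
\end{equation}
locally uniformly, and uniformly in $a$.

Fix $\bar s\ge2$ such that $\partial_sV_a\le-1$ for $s\ge\bar s$ and $-1\le\theta\le0$. Since $\partial_{y_3}u=\omega_3\partial_su$, formula \eqref{eq:sep} gives $L\partial_su=2s^{-2}\partial_su$. Lemma \ref{lem:mp}, applied to $\partial_su+\frac\delta3e^{-u}$ on $\{s>\bar s\}$, shows that $\partial_su<0$ there.

Let $v(s)$ be the restriction of $u$ to the axis. By \eqref{eq:limit}, $v'/\delta\to2s(a-3(s^2-1)^2)$. Also $v'$ depends continuously on $a$, because $u$ does and its Hessian is bounded. So we can choose $a=a(\delta)$ with $\max_{s\ge1/2}v'=0$. Let $s_0$ be the largest zero of $v'$, and put
\[
T=v(s_0),\qquad\Sigma=\{s=s_0,\ z=0\},\qquad x_0=(s_0e_3,0).
\]
As $\delta\to0$ we have $a\to0$, $s_0\to1$ and $T\to1$. By \eqref{eq:limit}, $v>T$ on $[0,\frac12]$. By Lemma \ref{lem:mono}, the flow is smooth before time $T$.

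For a polynomial $\phi(y)$, let $h_\phi$ solve $Lh_\phi=0$ on $\{u<T\}$ with boundary values $\phi/\F[U]$. This is the first variation of $u$ when $U$ is replaced by $U+\eps\phi$. Suppose that $\phi$ is a radial function times a spherical harmonic $Y$. By equivariance and Schur's lemma, $h_\phi=Y\chi(s,z)$, where $\chi$ depends only on the radial factor and the degree of $Y$.

\begin{proposition}\label{prop:base}
For $\delta$ small there are positive functions $c_1,c_2$ on $(0,1]$, and a polynomial $\phi_*$ with $h_{\phi_*}=\omega_3\chi_*(s,z)$, such that the following hold for every $\eta>0$. The constants may depend on $\delta,\eta,\phi,l$.
\begin{enumerate}
\item[(i)] As $r\to0$,
\[
\frac{\partial_su(s_0+r\xi,r\zeta)}{c_2(r)}\to-\xi^2+\frac{|\zeta|^2}m,\qquad
\frac{\chi_*(s_0+r\xi,r\zeta)}{c_1(r)}\to\xi,
\]
locally uniformly where defined, and smoothly where $\zeta\ne0$. For $r\le R$ and $p=1,2$,
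\[
C^{-1}(R/r)^{p-\eta}\le c_p(R)/c_p(r)\le C(R/r)^{p+\eta}.
\]
\item[(ii)] We have $|\nabla u|\ge c(T-u)^{2/3+\eta}$ on $\{u<T\}$.
\item[(iii)] Each $h_\phi$ extends continuously to $\Sigma$, and $|\nabla^lh_\phi|\le C|\nabla u|^{1-l-\eta}$ for $l\ge1$.
\item[(iv)] Every polynomial $b(\omega)$ equals $h_\phi|_\Sigma$ for some polynomial $\phi=\phi_b$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an iteration.} Let $P_1=y_3$ and $P_2=-y_3^2-2\theta$. For $p=2$ let $h=\partial_{y_3}u$. For $p=1$ let $h$ be any $h_\phi$ of the form $\omega_3\chi(s,z)$ that tends to zero at $x_0$. Say that $h$ is \emph{$\eps$-close at scale $r$, with constant $c>0$}, if $|h(x_0+rx)-cP_p(x)|\le\eps c$ for $x\in B_1$, wherever $h$ is defined.

There are $\kappa\in(0,\frac14)$ and $C$, and for each $\eps\in(0,1)$ a number $\tau(\eps)>0$, all independent of $\delta$, with the following property. Suppose that $h$ is $\eps$-close at scale $r$ with constant $c$, that $C\eps\le\frac12$, and that
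\begin{equation}\label{eq:flat}
r+r^{-1}\sup\nolimits_{B_r(x_0)}|\nabla_yu|\le\tau(\eps).
\end{equation}
Then $h$ is $\frac\eps2$-close at scale $\kappa r$, with a constant $c'$ such that $|c'/(\kappa^pc)-1|\le C\eps$.

To see this, take a sequence for which the left side of \eqref{eq:flat} tends to zero. By Lemma \ref{lem:cal}, the functions $h(x_0+r\,\cdot)/c$ subconverge to a solution $V$ of the heat equation with $|V-P_p|\le\eps$ and $V(0)=0$. By symmetry, $V$ depends only on $y_3$ and $\theta$. If $p=2$, then $v'\le0$ gives $V(\cdot,0)\le0$, so $\partial_{y_3}V(0)=0$. In both cases Taylor's theorem yields $V=(1+O(\eps))P_p+O(\eps|x|^{p+1})$. The claim follows for small $\kappa$.

\emph{Step 2: the case $p=2$ of (i), and (ii).} Fix a small $\eps_0$. The leading term of $\partial_{y_3}V_0$ at $(e_3,0)$ is $24P_2$. By \eqref{eq:limit}, if we choose first $r_1$ and then $\delta$ small, $\partial_{y_3}u$ is $\eps_0$-close at scale $r_1$, and $c/r_1$ is as small as we like. Near $x_0$ we have $|\nabla_yu|\le2|\partial_{y_3}u|$, and each step at least halves $c/r$. So the iteration continues forever, and the left side of \eqref{eq:flat} tends to zero. We may therefore let $\eps$ tend to zero along the iteration. Define $c_2(\kappa^ir_1)$ to be the successive constants, and extend it homogeneously to intermediate scales. This proves (i) for $p=2$.

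Write $d=\dist(\cdot,\Sigma)$. Near $\Sigma$ we now have
\begin{equation}\label{eq:vprime}
|\nabla_yu|\le Cc_2(d),\qquad v'(s_0\pm r)=-(1+o(1))c_2(r).
\end{equation}
In particular $s_0$ is the only point where $v=T$, and $\Sigma$ is the critical set of $u$ in $\{u\le T\}$. Let $B$ be large. If $|z|\ge Bc_2(d)$, then Lemma \ref{lem:cal}(a), at scale $2|z|$ about $(y,0)$, gives $|\nabla u|\ge|z|/2m$. Otherwise $|z|=o(d)$, and (i) gives $|\partial_su|\ge c_2(d)/2$. Thus
\begin{equation}\label{eq:grad}
C^{-1}(|z|+c_2(d))\le|\nabla u|\le C(|z|+c_2(d))\quad\text{near }\Sigma .
\end{equation}
Since $|T-u|\le Cd\,c_2(d)+\Lambda|z|^2$, this proves (ii).

\emph{Step 3: proof of (iii).} By Lemma \ref{lem:cal} there are $\kappa'$ small and $B$ large such that
\[
\osc_{B_{\kappa'r}(y,0)}h_\phi\le(\kappa')^{1-\eta}\osc_{B_r(y,0)}h_\phi
\]
whenever $(y,z)\in\{u\le T\}$ is near $\Sigma$ and $B(|z|+c_2(d))<r\le1/B$. Here $c_2(0)=0$, and oscillations are taken within $\{u<T\}$. The hypotheses of the lemma hold as $B\to\infty$, because $|\nabla_yu|\le C(c_2(d)+c_2(r))$ on the larger ball, and $T-u(y,0)\ge-\Lambda|z|^2$.

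Iterating at points of $\Sigma$ gives the continuous extension. Iterating at any other point $x$, and using \eqref{eq:grad}, bounds the oscillation on $B_{c|\nabla u(x)|}(x)$ by $C|\nabla u(x)|^{1-\eta}$. Interior parabolic estimates, which involve only earlier times, now give (iii).

\emph{Step 4: the case $p=1$ of (i).} Let $\phi_1=y_3$ and $\phi_2=y_3(s^2-10)$. As in \eqref{eq:limit}, $h_{\phi_1}\to y_3$ and $h_{\phi_2}\to y_3(s^2+10\theta)$ locally uniformly as $\delta\to0$. So there is $\lambda=1+o(1)$ such that $\phi_*=\phi_2-\lambda\phi_1$ satisfies $h_{\phi_*}(x_0)=0$. The limit of $h_{\phi_*}$ has leading term $2P_1$ at $(e_3,0)$. With $r_1$ and $\delta$ small enough, the iteration therefore applies as in Step 2.

\emph{Step 5: proof of (iv).} Let $\phi=s^lY$ be a harmonic polynomial, so that $h_\phi=Y\chi$. We first show that $\chi>0$ for $s>0$. For $l=0$ this is the maximum principle. For $l\ge1$ take $\phi=\operatorname{Im}(y_1+iy_2)^l$. By reflection symmetry, $h_\phi$ vanishes on the walls of the wedge $0<\arg(y_1+iy_2)<\pi/l$. By the strong maximum principle it is positive inside.

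The compact set $\{s=\frac12,\ u\le T\}$ consists of regular points, so the Harnack inequality bounds $\chi$ below on $\{s=\frac12,\ u<T\}$. By \eqref{eq:sep} and the maximum principle, $\chi\ge ce^{-4l(l+1)u}$ on $\{s\ge\frac12\}$. Hence $\chi|_\Sigma>0$, and (iv) follows by linearity.
\end{proof}

From now on $\delta$, and with it $K$, is fixed.

\subsection{The perturbed flows}
Fix a polynomial $b$ on $S^2$. For small $\rho>0$ put
\[
\Omega=\tfrac13\rho\,c_2(\rho),\qquad\phi=\frac{3\Omega}{c_1(\rho)}\,\phi_*+\Omega\,\phi_b,\qquad h=h_\phi .
\]
Let $\tilde u$ be the arrival time of the domain near $K$ defined by $U+\phi\ge0$. Its Hessian is bounded uniformly in $\rho$, and Lemma \ref{lem:mono} applies to it.

We write $f\lessapprox g$ if $f\le C_\eta\rho^{-\eta}g$ for every $\eta>0$. Then $\Omega\lessapprox\rho^3$, the coefficients of $\phi$ are $\lessapprox\rho^2$, and $|\tilde u-u|\lessapprox\rho^2$. Below, $X$ runs over a basis of the rotation fields of $\R^3$.

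\begin{lemma}\label{lem:error}
For small $\rho$, all critical points of $\tilde u$ lie in $\{u>T-\rho^{2.1}\}$. On $\{T/2\le u\le T-\rho^{2.1}\}$, the error $f=\tilde u-u-h$ satisfies
\[
|f|,\,|Xf|\le\rho^{3.6},\qquad|\nabla f|\lessapprox\rho^{2.2}.
\]
\end{lemma}

\begin{proof}
By smooth dependence on the initial data, $\tilde u$ has no critical points outside $\{u>T/2\}$, and $f$ and its derivatives are $\lessapprox\rho^4$ on $\{T/4\le u\le T/2\}$. We use a continuity argument. Suppose that $|f|,|Xf|\le\rho^{3.6}$ on $\{T/4\le u\le t\}$, where $t\le T-\rho^{2.1}$.

Let $T/2\le u(x)\le t$ and $r=|\nabla u(x)|$. By Proposition \ref{prop:base}, and since $Xh=h_{X\phi}$,
\[
\rho^{1.4}\lessapprox r,\qquad|\nabla^lh|+|\nabla^lXh|\lessapprox\rho^2r^{1-l}\quad(l\ge1).
\]
The set $B_{cr}(x)\cap\{u\le u(x)\}$ contains a cone with vertex $x$, of definite angle and of height comparable to $r$. We interpolate on this cone. As $\nabla^2f$ is bounded, we first get $|\nabla f|\le C\rho^{1.8}=o(r)$. Hence $|\nabla\tilde u|$ is comparable to $r$, and \eqref{eq:interior} applies to both $u$ and $\tilde u$. So $r^l(|\nabla^lf|+|\nabla^lXf|)\le C_l$ for all $l$. Interpolating with derivatives of arbitrarily high order gives
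\[
|\nabla^lf|+|\nabla^lXf|\lessapprox\rho^{3.6}r^{-l}\lessapprox\rho^{2.2}r^{1-l}.
\]
Therefore $w=\tilde u-u$ satisfies $|\nabla^lw|+|\nabla^lXw|\lessapprox\rho^2r^{1-l}$ for $l=1,2$.

Expanding the identity $\F[\tilde u]=\F[u]$ yields
\[
|Lf|=|Lw|\le C\bigl(r^{-2}|\nabla w|^2+r^{-1}|\nabla w||\nabla^2w|\bigr)\lessapprox\rho^4r^{-2}.
\]
The function $Xw=X\tilde u$ is annihilated by the linearization $\tilde L$ at $\tilde u$. Hence $LXf=(L-\tilde L)Xw$, and
\[
|LXf|\le C\frac{|\nabla w|}r|\nabla^2Xw|+C\Bigl(\frac{|\nabla^2w|}r+\frac{|\nabla w|}{r^2}\Bigr)|\nabla Xw|\lessapprox\rho^4r^{-2}.
\]
By Proposition \ref{prop:base}(ii), both bounds are $\lessapprox\rho^4(T-u)^{-2/3}/|\nabla u|$. Apply Lemma \ref{lem:inhom} on dyadic intervals of $T-u$ and sum. This gives $|f|+|Xf|\lessapprox\rho^4(\rho^{2.1})^{-1/6}=\rho^{3.65}$, which improves the assumed bound.
\end{proof}

\begin{proposition}\label{prop:model}
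There are times $t_\rho$ such that, as $\rho\to0$,
\begin{equation}\label{eq:model}
\frac{\tilde u((s_0+\rho\xi)\omega,0)-t_\rho}\Omega\to Q(\xi,\omega):=-\xi^3+3\omega_3\xi+b(\omega)
\end{equation}
in $C^1_{\rm loc}(\R\times S^2)$. For some $B$ independent of $\rho$, all critical points of $\tilde u$ in $\{\tilde u\le t_\rho\}$ satisfy $z=0$ and $|s-s_0|\le B\rho$.
\end{proposition}

\begin{proof}
Put $t_\rho=\tilde u(x_0)-\Omega b(e_3)$, so that $|t_\rho-T|\lessapprox\rho^2$. By Lemmas \ref{lem:mono} and \ref{lem:error}, a critical point in $\{\tilde u\le t_\rho\}$ lies on the axis and has $|v-T|\lessapprox\rho^2$. By \eqref{eq:vprime} it has $|s-s_0|\le\rho^{0.6}$.

Consider any point $x_1=(y_1,0)$ with $y_1=s_1\bar\omega$, $\bar\omega\in S^2$ and $|s_1-s_0|\le\rho^{0.6}$. Let $R=\rho+|s_1-s_0|$, fix a small $\kappa>0$, and set
\[
D=\{|z|<\kappa R,\ |y-y_1|<\rho^{-0.05}R\}.
\]
By \eqref{eq:vprime}, within distance $R$ of $D$ we have $|\nabla_yu|=o(R)$ and $|v-T|=o(R^2)$. Lemma \ref{lem:cal}(a) gives $u=T+\theta+o(R^2)$ on $\bar D$. So Lemma \ref{lem:error} applies on the face $S=\partial D\cap\{|z|=\kappa R\}$, where it gives $|\tilde u-u|\lessapprox\rho^{1.95}R$. In particular $\tilde u-u=o(R^2)$ on $S$. The Hessian bound now yields $\osc_D\tilde u\le C\kappa^2R^2$. Thus Lemma \ref{lem:mp} applies to $\tilde u$ on $D$, at scale $C\kappa R$. The weight on $\partial D\setminus S$ is smaller than any power of $\rho$, so only $S$ matters.

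Consider the solution $k=\bar\omega\cdot\nabla_y\tilde u$ and the constant
\[
k_0=v'(s_1)+\lambda\bar\omega_3,\qquad\text{where}\quad
\lambda=c_2(\rho)\frac{c_1(R)/R}{c_1(\rho)/\rho}\le C\frac\rho R\,c_2(R).
\]
On $S$ write $\tilde u=u+h+f$. The gradients of $f$ and of $\Omega h_{\phi_b}$ are $o(c_2(R))$. For the remaining terms we use Proposition \ref{prop:base}(i), together with interior estimates at scale $\kappa R$. With $q=|x-x_1|/R$, this gives on $S$
\[
\frac{|k-k_0|}{c_2(R)}\le\begin{cases}Cq+o(1),&q\le1,\\ C\kappa^{-1}q^3,&q\ge1.\end{cases}
\]
The weight in Lemma \ref{lem:mp} is $e^{-q/C\kappa}$, so $|k(x_1)-k_0|\le(C\kappa+o(1))c_2(R)$. Since $\kappa$ is arbitrary,
\begin{equation}\label{eq:radial}
\partial_s\tilde u(x_1)=v'(s_1)+\lambda\bar\omega_3+o(c_2(R)),
\end{equation}
uniformly in $x_1$. By \eqref{eq:vprime} this is negative if $|s_1-s_0|\ge B\rho$ and $B$ is large. This proves the statement about critical points.

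Now let $\xi=(s_1-s_0)/\rho$ be bounded. Then \eqref{eq:radial} reads
\[
\partial_s\tilde u(x_1)=c_2(\rho)(-\xi^2+\bar\omega_3+o(1))=\frac\Omega\rho\bigl(\partial_\xi Q+o(1)\bigr).
\]
For the angular derivatives, note that on $S$
\[
\frac{X\tilde u}\Omega=\frac{3\chi_*}{c_1(\rho)}X\omega_3+h_{X\phi_b}+o(1).
\]
By Proposition \ref{prop:base}, this differs from $XQ(\xi,\bar\omega)$ by at most $Cq+o(1)$ for $q\le1$, and by at most $Cq^2$ for $q\ge1$. The same application of Lemma \ref{lem:mp} gives $X\tilde u(x_1)=\Omega(XQ+o(1))$. Together with the choice of $t_\rho$, this proves \eqref{eq:model}.
\end{proof}

\subsection{Conclusion of the argument}
Let $G=2\max\{\omega_3,0\}^{3/2}$, a $C^1$ function on $S^2$. We have $\partial_\xi Q=0$ exactly when $\xi=\pm\sqrt{\omega_3}$, and there $Q=b\pm G$ and $\nabla_\omega Q=\nabla(b\pm G)$. Use the coordinates of Section \ref{sec:spiral}, and let $\Delta=\{\varrho\le\frac14\}$. Given $N$, we claim that there is a polynomial $b$ such that:
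\begin{enumerate}
\item[(1)] $b+G$ and $b-G$ have no critical points in $\{\omega_3\ge0\}$;
\item[(2)] $b-G<0$ on $\Delta$, and $b+G<0$ on $\Gamma_-$;
\item[(3)] $b+G>0$ at some point $\omega^*$ with $\varrho<\frac1{10}$.
\end{enumerate}
These conditions are open in $C^1$, so it suffices to find a smooth $b$.

We have $\partial_{p_1}G<0$ on the half-disc $\{p_1>0,\ |p|<1\}$. Let $\chi$ be a cutoff function supported there and equal to $1$ on $\Delta$. Fix $C_0>\sup|\partial_{p_1}G|$, and define a smooth function $b_0$ by
\[
\partial_{p_1}b_0=-\chi\,\partial_{p_1}G+(1-\chi)C_0,\qquad b_0=-\chi G\ \text{ on }\{p_1=\tfrac12\}.
\]
Then $b_0+G=0$ on $\Delta$. Moreover $\partial_{p_1}(b_0+G)\ge0$ and $\partial_{p_1}(b_0-G)>0$ everywhere. The function $b_1=\varrho\cos(\vartheta-\psi_N(\varrho))$ is a linear function composed with a diffeomorphism. So it has no critical points, and it equals $p_1-\frac12$ for $\varrho\ge\frac15$. For small $\eps>0$, the function $b=b_0+\eps b_1$ satisfies (1)--(3).

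By (1), $Q$ has no critical points. By Proposition \ref{prop:model}, the perturbed flow is smooth up to and including time $t_\rho$, if $\rho$ is small. In particular $\tilde M_{t_\rho}$ is a sphere. By Lemma \ref{lem:mono}, its projection to the axis is $\{y:\tilde u(y,0)\ge t_\rho\}$. This set contains $y=0$. By (3) and \eqref{eq:model}, it also contains the point $(\xi,\omega)=(\sqrt{\omega_3^*},\omega^*)$.

A path in this set from the second point to the first must leave the box
\[
\{\omega\in\Delta,\ -\sqrt{\omega_3}\le\xi\le\xi_1\},
\]
where $\xi_1>1$ is so large that $Q(\xi_1,\cdot)<0$. In the box we have $Q\le b+G$. By (2), $Q$ is negative on the two faces $\xi=-\sqrt{\omega_3}$ and $\xi=\xi_1$, and over $\Gamma_-$. By \eqref{eq:model}, the path avoids these compact sets. Its $\omega$-component therefore crosses the annulus without meeting $\Gamma_-$, and so
\[
\diam(\tilde M_{t_\rho},d_{t_\rho})\ge c(N-2\pi).
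\]
The domain $K$ does not depend on $N$. For each $N$, the perturbed domains converge smoothly to $K$ as $\rho\to0$. A diagonal sequence proves Theorem \ref{thm:fail}(a). \qed

\section{Proof of Theorem \ref{thm:riem}}\label{sec:riem}

Let $m=n-2$ and $(y,z)\in\R^2\times\R^{m+1}$, with polar coordinates $(\varrho,\vartheta)$ for $y$. Choose a smooth function $g$ on $\R^2$ that is positive off the origin, constant near infinity, and given near the origin by
\[
g=\exp(-\log^2\varphi),\qquad\varphi=\varrho\bigl(2+\cos(\vartheta-\varrho^{-2})\bigr).
\]
It vanishes to infinite order at $0$. Differentiating along the curves $\vartheta-\varrho^{-2}=\text{const}$ shows that $|\nabla\varphi|\ge c\varrho^2$. Hence the small sublevel sets of $g$ are smooth discs, and there is an integer $p\ge1$ with
\begin{equation}\label{eq:temp}
\|g\|_{C^2(B_{10|y|})}\le|y|^{-p}\min\{g(y),|\nabla g(y)|\}\qquad\text{for small }y\ne0 .
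\end{equation}
The minimum on the right is at least $\exp(-C\log^2|y|)$. Put
\[
U=\theta-g(y),\qquad\ell_i=2^{-i},\qquad\sigma_i=\ell_i^{2p+2},\qquad t_i=-\sigma_i^2 .
\]
We call a function \emph{negligible} at stage $i$ if each of its derivatives, including the zeroth, is bounded by $C\sigma_i^l$ for every $l$, with constants independent of $i$ and of the large integer $J$ below.

We will run the Euclidean flow, and reset it to a level set of $U$ near $y=0$ at each time $t_i$. The resets will then be absorbed into the metric.

\subsection{A flow with resets}
Start at time $t_J$ with $K^J=\{U\ge t_J\}$. As in Section \ref{sec:pre}, this is a three-convex ball to which Lemma \ref{lem:hess} applies, uniformly in $J$. Fix a corresponding $\alpha\le\frac12$. We construct smooth $O(m+1)$-invariant balls $K^i$, $i\ge J$, such that:
\begin{enumerate}
\item[(H1)] $K^i$ is three-convex and $\alpha$-noncollapsed, lies in $\{\theta\ge t_i\}$, and satisfies the hypothesis of Lemma \ref{lem:mono}.
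\item[(H2)] Over $\{|y|\le17\ell_i\}$ we have $K^i=\{U_i\ge t_i\}$, where $U_i=\theta-g_i(y)$. The function $g_i$ is negligible, equals $g$ for $|y|\le10\ell_i$, and satisfies
\[
\|g_i-g\|_{C^1}\le C\sigma_i\ell_i^{-1}\|g\|_{C^2(B_{20\ell_i})}.
\]
\item[(H3)] Over $\{|y|\ge6\ell_i\}$, the domain $K^{i+1}$ agrees with the evolution of $K^i$ from time $t_i$ to time $t_{i+1}$. This evolution is smooth.
\end{enumerate}

Suppose that $K^J,\dots,K^I$ have been constructed. Evolve $K^I$ until $t_{I+1}$ or its first singular time, whichever comes first. Let $u$ denote the resulting piecewise defined arrival time. Away from the resets it is a smooth solution.

\emph{Hessian bound.} We claim that $|\nabla^2u|\le\Lambda$, independently of $I$ and $J$. During stage $J$ this is Lemma \ref{lem:hess}. During stage $i>J$, the interior balls give $1/H\le C\sigma_i$. Fix a small $c$. If the backward parabolic ball of radius $c/H$ about a point meets no reset, then (F2) applies. Otherwise the point lies over $\{|y|\le13\ell_i\}$, at a time before $t_i+Cc^2\sigma_i^2$. There the claim follows from (H2) and pseudolocality \cite{INS}.

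\emph{Comparison with $U_i$.} Fix $y'$ with $|y'|\le16\ell_i$, and let $\Delta$ be the disc of radius $\sqrt{\sigma_i}$ about $y'$. Put $G=\|g_i\|_{C^2(\Delta)}$. On $\partial K^i$ over $\Delta$ we have $\F[U_i]=1+O(G)$. By \eqref{eq:bdry}, the solutions
\[
\nabla_yu+\nabla g_i(y'),\qquad u-\tfrac12(y-y',z)\cdot\nabla u+g_i(y')
\]
of the linearized equation are bounded there by $CG(\sigma_i+|y-y'|)$. Apply Lemma \ref{lem:mp}, at scale $\sigma_i$, on the part of $K^i$ over $\Delta$. For $f=u-U_i$ we obtain, on the fiber over $y'$,
\[
|\nabla_yf|+|f-\tfrac12z\cdot\nabla_zf|\le E:=C\bigl(G\sigma_i+e^{-1/\sqrt{\sigma_i}}\bigr).
\]
Thus the radial derivative of $f/|z|^2$ is bounded by $2E/|z|^3$. Integrating inward from $\partial K^i$, where $f=0$, gives
\begin{equation}\label{eq:fiber}
|f|+|z\cdot\nabla_zf|+|\nabla_yf|\le CE .
\end{equation}
This holds from time $t_i$ on, for as long as the flow is smooth and no later reset has occurred over $\Delta$.

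In particular, during stage $i$ both $|z|$ and $|\nabla u|$ are comparable to $\sigma_i$ over $\{|y|\le16\ell_i\}$. Local derivative estimates and interpolation show that
\begin{equation}\label{eq:negl}
u-U\ \text{ is negligible during stage $i$, over }\{|y|\le15\ell_i\}.
\end{equation}
Over $\{|y|\le9\ell_i\}$ all these estimates involve only $g$. So their constants do not accumulate in the induction.

\emph{No singularity forms.} By the above, a first singular point at a time at most $t_{I+1}$ would lie over some $y'$ with $|y'|>8\ell_I$. Let $i\in[J,I]$ be minimal with $|y'|>8\ell_i$. Then $|y'|\le16\ell_i$, or else $i=J$ and $g_i=g$ everywhere. No reset occurs over $\Delta$ after time $t_i$. By (H2), \eqref{eq:temp} and $\sqrt{\sigma_i}=\ell_i^{p+1}$,
\[
|\nabla g_i-\nabla g(y')|\le\tfrac12|\nabla g(y')|\quad\text{on }\Delta .
\]
Let $e=-\nabla g(y')/|\nabla g(y')|$. Since $\F[U_i]\le3$, formula \eqref{eq:bdry} gives $\partial_eu\ge\frac16|\nabla g(y')|$ on $\partial K^i$ over $\Delta$. By Lemma \ref{lem:mp},
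\[
\partial_eu\ge\tfrac16|\nabla g(y')|-Ce^{-1/\sqrt{\sigma_i}}>0
\]
on the fiber over $y'$, up to the singular time. This is a contradiction.

\emph{The next reset.} Over $\{|y|\le9\ell_I\}$, the domain at time $t_{I+1}$ has the form $\{\theta-\hat g(y)\ge t_{I+1}\}$. By \eqref{eq:fiber} and \eqref{eq:negl}, $\hat g$ is negligible and $\|\hat g-g\|_{C^1}\le C\sigma_I\|g\|_{C^2(B_{10\ell_I})}$. Define $K^{I+1}$ by interpolating, with a standard cutoff function, between $g$ on $\{|y|\le5\ell_I\}$ and $\hat g$ on $\{|y|\ge6\ell_I\}$. Then (H2) and (H3) hold.

The conditions in (H1) are preserved by the flow. The tangent balls have radius at most $C\sigma_I$, so the reset can affect these conditions only over $\{|y|\le7\ell_I\}$. There the new hypersurface is a negligible perturbation of a round cylinder, and $g_{I+1}\ge0$. Hence (H1) holds too, and the induction is complete.

\subsection{The shape of the time slices}
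Over the annuli $\mathcal R_i=\{7\ell_i\le|y|\le9\ell_i\}$, estimate \eqref{eq:fiber} holds for all later times. By \eqref{eq:temp} it gives $|u-U|=o(g(y))$. So the whole fiber over $y\in\mathcal R_i$ is swept out before time $0$, and
\begin{equation}\label{eq:axis}
u(y,0)=-(1+o(1))\,g(y)\qquad(y\in\mathcal R_i,\ i\to\infty).
\end{equation}
The domains are connected, contain the origin, and lie in $\{\theta\ge t\}$. They therefore shrink to the origin as $t\nearrow0$.

For $t$ near $0$, let $w=\exp(-\sqrt{\log(1/|t|)})$, so that $g=|t|$ where $\varphi=w$. The annulus $\{0.4w\le\varrho\le0.9w\}$ contains an annulus with ratio of radii $1.1$ that lies in some $\mathcal R_i$. On the latter annulus, \eqref{eq:axis} shows that the projection of the time-$t$ slice contains the spiral $\{\varphi=\varrho\}$ and misses the spiral $\{\varphi=3\varrho\}$. By \eqref{eq:spiral}, the slice has intrinsic diameter at least $c/w$.

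\subsection{The ambient metric}
Let $\chi_0$ be a cutoff function equal to $1$ on $[0,13]$ and to $0$ on $[14,\infty]$. On $K^J\setminus\{0\}$ put
\[
\chi=\chi_0\bigl(|y|\,|\theta|^{-1/(4p+4)}\bigr),\qquad\tilde u=\chi U+(1-\chi)u .
\]
The reset at time $t_i$ takes place where $|y|\le12\ell_i$ and $|\theta|=(1+o(1))\sigma_i^2$. So $\chi=1$ near all resets, and $\tilde u$ is well defined and smooth. By \eqref{eq:negl}, all derivatives of $\tilde u-\theta$ are $O(|z|^l)$ on the support of $\chi$, for every $l$ and uniformly in $J$.

Hence $\tilde u$ has no critical points in $K^J\setminus\{0\}$, and its level sets are three-convex spheres shrinking to the origin. At time $t$ they differ from the slices above only where $|y|\le15|t|^{1/(4p+4)}=o(w)$. So the diameter bound persists.

Let $\nu=\nabla\tilde u/|\nabla\tilde u|$. The tensor $(\F[\tilde u]-1)\,\nu\otimes\nu$ vanishes off the support of $\chi$. On that support, the derivatives of $\nu$ grow at most like powers of $1/|z|$. Thus the tensor extends smoothly by zero to the origin, and tends to zero in $C^\infty$ as $J\to\infty$. Multiply it by a cutoff function of $\tilde u$ that vanishes near $\partial K^J$ and equals $1$ for $\tilde u\ge t_*:=t_{J+1}$. Add the result to the Euclidean metric. The perturbation is supported in $K^J$, and still tends to zero in $C^\infty$.

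On $\{\tilde u\ge t_*\}$, the new metric has the same restrictions to the level sets, and the same normal direction. Normal lengths are multiplied by $\sqrt{\F[\tilde u]}$, so second fundamental forms are divided by this factor. The level sets remain three-convex, and their speed and mean curvature both equal $\sqrt{\F[\tilde u]}/|\nabla\tilde u|$. They therefore move by mean curvature, which proves Theorem \ref{thm:riem}. \qed

\appendix
\section{A Hessian bound for thin domains}

\begin{lemma}\label{lem:hess}
Let $K$ be compact. Let $U$ be smooth on the unit neighborhood of $K$, with $K=\{U\ge0\}$ and $|\nabla^lU|\le B$ for $1\le l\le7$. Suppose that $\nabla U\ne0$ and $\F[U]\ge\frac12$ on $\partial K$. Then $\partial K$ is $\alpha$-noncollapsed and $|\nabla^2u|\le\Lambda$ on $K$, where $\alpha$ and $\Lambda$ depend only on $n$ and $B$.
\end{lemma}

\begin{proof}
At critical points the bound follows from (F3). At regular points the components of $\nabla^2u$ are, up to sign, $A/H$, $\nabla H/H^2$ and $(\Delta H+|A|^2H)/H^3$.

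For $p\in\partial K$, the number $r_p=|\nabla U(p)|$ is comparable to $1/H(p)$. Taylor's theorem gives interior and exterior tangent balls of radius $r_p/2B$, which proves noncollapsing. After rescaling by $1/r_p$, the boundary is a single graph near $p$, with bounded $C^7$-norm and with mean curvature bounded below. By pseudolocality \cite{INS} and parabolic estimates up to the initial time, it remains a graph for a definite time, with $A$, $\nabla A$, $\nabla^2A$ and $1/H$ bounded. This bounds $\nabla^2u$ on $K\cap B_{cr_p}(p)$.

Now let $x$ be a regular point, and fix a small $\eps$. If $u(x)\ge\eps|\nabla u(x)|^2$, apply (F2) with $r=\sqrt\eps\,|\nabla u(x)|$. Otherwise, let $B_R(q)\subset K$ be the interior tangent ball at $x$, with $R=\alpha|\nabla u(x)|$. Comparison with spheres gives
\[
\dist(x,\partial K)\le\sqrt{2nu(x)}\le C\sqrt\eps R .
\]
Let $p\in\partial K$ be nearest to $q'=(x+q)/2$. Then $R/2\le|p-q'|\le R/2+C\sqrt\eps R$. In particular $H(p)\le2n/R$, so $r_p\ge R/4n$. Since $|p-q|\ge R$, the parallelogram law gives $|p-x|^2\le C\sqrt\eps R^2$. For small $\eps$ we conclude that $x\in B_{cr_p}(p)$, where the bound is already known.
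\end{proof}

\begin{thebibliography}{CHN}

\bibitem[AAG]{AAG} S. Altschuler, S. Angenent, Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).

\bibitem[An]{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem[AV]{AV} S. Angenent, J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).

\bibitem[CHN]{CHN} J. Cheeger, R. Haslhofer, A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013).

\bibitem[CGG]{CGG} Y.-G. Chen, Y. Giga, S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).

\bibitem[CM1]{CM1} T. Colding, W. Minicozzi, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).

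\bibitem[CM2]{CM2} T. Colding, W. Minicozzi, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).

\bibitem[CM3]{CM3} T. Colding, W. Minicozzi, \emph{Differentiability of the arrival time}, Comm. Pure Appl. Math. 69 (2016).

\bibitem[Du]{Du} W. Du, \emph{Bounded diameter under mean curvature flow}, arXiv:2004.03769.

\bibitem[EH]{EH} K. Ecker, G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).

\bibitem[ES]{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).

\bibitem[FHW]{FHW} H. Fang, Y. Han, Z. Wang, \emph{Structure of singular sets for mean convex mean curvature flows}, arXiv:2612.28123.

\bibitem[FL]{FL} H. Fang, Y. Li, \emph{Volume estimates for the singular sets of mean curvature flows}, arXiv:2504.09811.

\bibitem[GH]{GH} P. Gianniotis, R. Haslhofer, \emph{Diameter and curvature control under mean curvature flow}, Amer. J. Math. 142 (2020); arXiv:1710.10347.

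\bibitem[HK]{HK} R. Haslhofer, B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[He]{He} J. Head, \emph{On the mean curvature evolution of two-convex hypersurfaces}, J. Differential Geom. 94 (2013).

\bibitem[HJ]{HJ} Y. Huang, W. Jiang, \emph{The bounded diameter conjecture and sharp geometric estimates for mean curvature flow}, arXiv:2510.17060.

\bibitem[INS]{INS} T. Ilmanen, A. Neves, F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).

\bibitem[Sa]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[SX]{SX} A. Sun, J. Xue, \emph{Mean curvature flows with cylindrical singularities II: stability and genericity}, arXiv:2609.19390.

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.

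\bibitem[To]{To} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008).

\bibitem[Ts]{Ts} R. Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.

\bibitem[W1]{W1} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem[W2]{W2} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\end{thebibliography}

\end{document}
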